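\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{exam}[theorem]{Example}
\newtheorem{defnot}[theorem]{Definitions and Notations}
\theoremstyle{remark}
\newtheorem{remk}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\npar}{par}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Bun}{Bun}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\cEnd}{\mathcal{E}nd\,}
\newcommand{\kk}{\mathbf k}
\newcommand{\gm}{\mathfrak m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
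\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}

\title[Parameters of Cohen--Macaulay modules]{On the number of parameters of Cohen--Macaulay modules over surface singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section*{Introduction}

In characteristic $0$, the work on maximal Cohen--Macaulay modules over a normal surface singularity $X$ has led to the following picture.
\begin{itemize}
\item There are finitely many indecomposable modules exactly when $X$ is a quotient singularity \cite{aus,esn}.
\item The other log canonical singularities are \emph{tame}: indecomposable modules depend on at most one parameter. This is due to Kahn \cite{kah} for simple elliptic singularities and to Drozd, Greuel and Kashuba \cite{dgk} in general.
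\item The minimally elliptic singularities that are not log canonical are \emph{wild} \cite{dgk}. In particular, they have families of indecomposable modules with arbitrarily many parameters. Fern\'andez de Bobadilla and Romano-Vel\'azquez \cite{fr} found such families over all Gorenstein singularities that are not log canonical.
\end{itemize}
It was conjectured in \cite{dgk} that wildness holds for every $X$ that is not log canonical.

These results do not say \emph{how many} parameters there are in a given rank. For representations of quivers the answer is given by Kac's theorem \cite{kac}, and for vector bundles of rank $r$ on a curve of genus $g\ge2$ it is $(g-1)r^2+1$. We study the same question for surface singularities. Denote by $p(r,X)$ the largest dimension of a family of Cohen--Macaulay modules of rank $r$ in which each isomorphism class occurs finitely often. It turns out to be governed by two invariants of the resolution graph:
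\begin{itemize}
\item Wahl's characteristic number $\vol(X)=-P\cdot P$ \cite{wa1};
\item a number $\ka(X)$ that, over $\CC$, is minus the sum of the orbifold Euler characteristics of the bases of the Seifert pieces of the link.
\end{itemize}

Let $X$ be any normal surface singularity that is not log canonical, over an algebraically closed field of any characteristic. Our main results are these.
\begin{itemize}
\item (Theorems \ref{lower} and \ref{upper}.) We always have
\[
\max\Bigl\{\frac{\vol(X)}8,\frac{\ka(X)}{12},\frac1{84}\Bigr\}\,r^2-O(r)\le p(r,X)\le 43\bigl(\vol(X)+\ka(X)\bigr)r^2 .
\]
So the growth of $p(r,X)$ is determined up to an absolute factor.
\item (Theorem \ref{exact}.) If the curves at the rupture vertices of the graph have sufficiently negative self-intersections, then
\[
p(r,X)=\tfrac12\ka(X)\,r^2+O(r).
\]
In particular, the universal constant $1/84$ is attained.
\item (Theorem \ref{cover}.) Over $\CC$ the constant $1/8$ is optimal too, and it is approached by the coverings of every such $X$:
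\[
\frac{\vol(X)}8=\inf_{X'\to X}\ \frac1{\deg(X'/X)}\,\limsup_{r\to\infty}\frac{p(r,X')}{r^2},
\]
where $X'$ runs through the finite coverings unramified outside the singular point.
\end{itemize}
The upper limit of $p(r,X)/r^2$ does not change if only indecomposable modules are counted (Corollary \ref{indec}). We do not determine its exact value for every $X$. What remains open is stated in the last section.

As in \cite{kah,dgk}, we pass from modules to vector bundles on a cycle. In place of Kahn's full sheaves we use parabolic extensions that are semistable of degree $0$ on each exceptional curve. The advantage is that this condition is open in families. For one exceptional divisor, closely related optimal extensions were constructed by Chen and Sun \cite{cs} and by Hada \cite{had}, in the spirit of Langton \cite{lan}. Other borrowed ideas are credited where they are used.

\section{Generalities}

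\begin{defnot}\label{dn1}
\begin{itemize}
\item $\kk$ is an algebraically closed field and $X=\Spec A$, where $A$ is a complete normal local $\kk$-algebra of dimension $2$ with maximal ideal $\gm$ and residue field $\kk$. Cohen--Macaulay modules are always maximal. They are the same as vector bundles on $\breve X=X\setminus\{\gm\}$.

\item $\widetilde X\to X$ is the smallest resolution whose exceptional curve has smooth components and normal crossings. A component is \emph{central} (a rupture vertex) if it has positive genus or meets the others in at least three points. An \emph{arm} is a chain of non-central components that is attached at one end to a central component and meets no other component. Its \emph{order} $n\ge2$ is the absolute value of the determinant of its intersection matrix.

\item $E_1,\dots,E_s$ are the components outside the arms. Their intersection points are called \emph{nodes}. The curve $E_i$ has genus $g_i$, self-intersection $-b_i$ on $\widetilde X$, and contains $\nu_i$ nodes. Put
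\[
\ka_i=2g_i-2+\nu_i+\sum_{\text{arms at }E_i}\Bigl(1-\frac1n\Bigr),\qquad \ka=\ka(X)=\sum_i\ka_i .
\]

\item By the list of log canonical graphs \cite[Section 3.3]{kol}, $X$ fails to be log canonical exactly when some central component has $\ka_i>0$. \emph{We assume this from now on.} Then all $\ka_i\ge0$. Call $E_i$ \emph{hyperbolic} if $\ka_i>0$ and \emph{Euclidean} if $\ka_i=0$. A Euclidean component is rational. It is either a \emph{bridge} ($\nu_i=2$, no arms) or a \emph{fork} ($\nu_i=1$, two arms of order $2$). For a hyperbolic component with $a_i$ arms the definition gives
\begin{equation}\label{small}
\ka_i\ge1/42,\qquad \ka_i\ge\nu_i/6,\qquad 2\nu_i+a_i\le2\ka_i+4 .
\end{equation}

\item $Y$ is obtained from $\widetilde X$ by contracting the arms, and $E=\sum E_i$. Intersection numbers are taken on $Y$. So $(K_Y+E)\cdot E_i=\ka_i$, and $\delta_i=-E_i^2$ satisfies $\delta_i\ge b_i-a_i$. For a bridge $\delta_i=b_i$, and for a fork $\delta_i=b_i-1$.

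\item A \emph{cycle} is a sum $D=\sum d_iE_i$ with $d_i\in\QQ$. It is \emph{positive} if all $d_i>0$. Negative definiteness gives the \emph{maximum principle}: if for each $i$ either $D\cdot E_i\le0$ or $d_i\ge0$, then $D\ge0$.

\item $\Theta=\sum\theta_iE_i$ is the cycle with $\Theta\cdot E_i=-\ka_i$ for all $i$. It is positive. The pull-back of $-\Theta$ to $\widetilde X$ is the nef part $P$ in the Zariski decomposition of the log canonical divisor. Thus Wahl's number is
\[
\vol(X)=-\Theta^2=\sum_i\theta_i\ka_i .
\]
\end{itemize}
\end{defnot}

We treat parabolic bundles as bundles on root stacks; see \cite{aov,bv}.

\begin{defnot}\label{dn2}
\begin{itemize}
\item At a contracted arm of order $n$, the pair $(Y,E)$ is formally the quotient of a plane with a coordinate axis by $\mu_n$, acting freely outside the origin \cite[Section 3.3]{kol}. Let $\cY_1\to Y$ be the regular stack with these stabilizers, that is, $\cY_1=[\Spec_Y\bigoplus_{j\in\ZZ}\cO(jE)/\mathbb G_m]$.

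\item $\cY=\cY_N$ is obtained from $\cY_1$ by taking the $N$-th root $\cE_i=E_i/N$ of every $E_i$. We call $N$ the \emph{level} and put $\cE=\sum\cE_i$. The stack $\cY$ is regular and tame, so direct image to $Y$ is exact and $H^2$ of coherent sheaves vanishes. A cycle $D$ with $ND$ integral defines a line bundle $\cO(D)$. A positive one also defines a closed substack containing $\cE$.

\item Pull-back from level $N$ to a multiple of $N$ preserves homomorphisms and cohomology of vector bundles, both on $\cY$ and on $\cE$. Unless a level is specified, we take it sufficiently divisible.

\item Serre duality holds on $\cE$ with the sheaf $\omega=\cO(K_Y+E)|_\cE$, which has degree $\ka_i$ on $\cE_i$. Degrees are normalized by $\deg\cO(D)|_{\cE_i}=D\cdot E_i$.

\item $\cE_i$ is a $\mu_N$-gerbe over the orbifold curve $C_i$, which is $E_i$ with order $N$ at the nodes and order $n$ at each arm of order $n$. For a bundle $F$ and $c\in\frac1N\ZZ$, let $F_i^c$ be the bundle on $C_i$ given by the $\mu_N$-invariant part of $F(-cE_i)|_{\cE_i}$. For other $c$ put $F_i^c=0$. Then
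\[
F|_{\cE_i}=\bigoplus_{0\le c<1}F_i^c\otimes\cO(cE_i),
\]
and homomorphisms and subbundles respect this decomposition.

\item $F$ is \emph{balanced along $E_i$} if $F|_{\cE_i}$ is semistable of degree $0$. Equivalently, each non-zero $F_i^c$ is semistable of slope $c\delta_i$. We call $F$ \emph{balanced} if this holds for all $i$.
\end{itemize}
\end{defnot}

Let $C$ be a smooth projective orbifold curve of genus $g$. Its canonical degree is $k_C=2g-2+\sum(1-1/n)$, summed over the orders of its orbifold points. At a point of order $n$, a bundle $G$ has $\rk G$ \emph{weights} in $\frac1n\ZZ\cap[0,1)$, and
\[
\chi(G)=\deg G+(1-g)\rk G-(\text{sum of all weights}).
\]
Call $G$ \emph{even} if at each orbifold point all $n$ weights occur equally often. The tensor product of an even bundle with any bundle is even. Writing $\mu$ for the slope, we get
\begin{align}
\chi(G)&=\rk G\,(\mu(G)-k_C/2)&&\text{if $G$ is even},\label{rr1}\\
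\chi(G,G)&\ge-k_C(\rk G)^2/2&&\text{for every $G$}.\label{rr2}
\end{align}
For \eqref{rr2}, note that if the weights of $G$ at a point have multiplicities $m_1,\dots,m_n$, those of $\cEnd G$ add up to $((\rk G)^2-\sum m_j^2)/2$.

By the \emph{slopes} of $G$ we mean its Harder--Narasimhan slopes. Suppose that $\mu_{\max}(G')-\mu_{\min}(G)\le\mu$. If $\mu<0$, then $\Hom(G,G')=0$. If $\mu\ge0$, evaluation at $\lfloor\mu\rfloor+1$ ordinary points is therefore injective, so
\begin{equation}\label{hom}
\dim\Hom(G,G')\le(\mu+1)\rk G\,\rk G' .
\end{equation}

\begin{lemma}\label{ss}
If $k_C\ge0$ and $\mu\in\QQ$, there are even semistable bundles of slope $\mu$ on $C$ in every sufficiently divisible rank.
\end{lemma}
\begin{proof}
For sufficiently divisible $r$ there are even bundles $G$ of rank $r$ and slope $\mu$. They form a smooth stack of dimension $-\chi(G,G)$. Take a non-empty open substack of finite type. The destabilizing sequences $0\to G_1\to G\to G_2\to0$ of its members have finitely many numerical types. The stack of all sequences of one type has dimension
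\[
-\chi(G_1,G_1)-\chi(G_2,G_2)-\chi(G_2,G_1)=-\chi(G,G)+\chi(G_1,G_2).
\]
With $r_1=\rk G_1$, formulas \eqref{rr1} and \eqref{rr2} give
\begin{align*}
\chi(G_1,G_2)&=\chi(G_1,G)-\chi(G_1,G_1)\\
&\le r_1r(\mu-\mu(G_1))-k_Cr_1(r-r_1)/2<0 .
\end{align*}
So these stacks cannot cover the chosen substack.
\end{proof}

\section{Balanced extensions of Cohen--Macaulay modules}

Let $M$ be a Cohen--Macaulay module of rank $r$ with generic fibre $V$. An \emph{extension} of $M$ is a vector bundle on some $\cY_N$ that restricts to $M$ on $\breve X$. Let $v_i$ be the valuation of $E_i$. A \emph{norm} at $E_i$ is a function on $V$ of the form
\[
w_i\Bigl(\sum_kf_ke_{ik}\Bigr)=\min_k\bigl(v_i(f_k)+c_{ik}\bigr),
\]
where $e_{i1},\dots,e_{ir}$ is a basis of $V$ and $c_{ik}\in\RR$. Rescaling the basis, we may take $c_{ik}\in[0,1]$.

Reflexive sheaves on $\cY$ are locally free and are determined in codimension one. Hence extensions $F$ of level $N$ correspond to systems of norms $w=(w_1,\dots,w_s)$ with values in $\frac1N\ZZ$. The generic fibre of $F_i^c$ is $\{w_i\ge c\}/\{w_i>c\}$.

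\begin{theorem}\label{exist}
Every Cohen--Macaulay module of rank $r$ has a balanced extension, of a level depending only on $X$ and $r$.

More generally, let $S\subseteq\{1,\dots,s\}$, and let norms $w_i$ of level $N_0$ be given for $i\notin S$. They can be completed to an extension that is balanced along all $E_i$ with $i\in S$, of a level depending only on $X$, $r$ and $N_0$.
\end{theorem}
\begin{proof}
We minimize an energy built from Wahl's modified Euler characteristic \cite{wa2}. Let $m$ be a common multiple of the orders of the arms, and let $B=\bigoplus_{j=0}^{m-1}\cO(jE)$ on $\cY_1$. At level one, $B$ is even on each $C_i$. So there are rational constants $\gamma_i$ with $\chi(W\otimes B)=m(\deg W+\gamma_i\rk W)$ for all bundles $W$ on that curve. For an extension $F$ of level one put
\[
\psi(F)=\dim\frac{H^0(\breve X,F\otimes B)}{H^0(\cY_1,F\otimes B)}+\dim H^1(\cY_1,F\otimes B).
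\]
This is a non-negative integer. If $F'\subseteq F$, then $\psi(F')-\psi(F)=\chi((F/F')\otimes B)$.

For a system $w$ of real norms and $t\in\RR^s$, let $F_t$ be the extension of level one defined by the conditions $w_i\ge t_i$. Taking all $c_{ik}\in[0,1]$, define
\[
e(w)=\frac1m\int_{[0,1]^s}\psi(F_t)\,dt+\sum_{i,k}\frac{\delta_i}2\,(c_{ik}^2-c_{ik}).
\]
This number depends only on $w$, and it is bounded below. We vary the $w_i$ with $i\in S$.

\emph{The minimum is attained.} Fix the bases, and let the $c_{ik}$ with $i\in S$ run through the polytope $\Pi$ given by $0\le c_{i1}\le\dots\le c_{ir}\le1$. For $t\in(0,1)^s$ the bundle $F_t$ depends only on the numbers $k_i=\#\{k: c_{ik}<t_i\}$. Call it $F[k]$, and let $F[k_i]$ be the bundle obtained by replacing all other entries of $k$ by $0$.

The sheaf $F[0]/F[k]$ embeds into $\bigoplus_iF[0]/F[k_i]$, with cokernel supported at the nodes. At $x\in E_i\cap E_j$ this cokernel is $F[0]/(F[k_i]+F[k_j])$, a quotient of the fibre of $F[0]$. Therefore
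\[
\psi(F[k])=\psi(F[0])+\sum_i\chi_i(k_i)-m\sum_x\ell_x(k_i,k_j)
\]
with integers $\chi_i(k_i)$ and $0\le\ell_x\le r$. The $t_i$ with a given $k_i$ fill the interval between two consecutive terms of $0,c_{i1},\dots,c_{ir},1$. So a fixed multiple of $e|_\Pi$ is a polynomial of degree at most $2$ with integer coefficients. Its quadratic part belongs to a finite set that depends only on $X$, $r$ and $N_0$.

Choose a minimum point of $e|_\Pi$ in a face of least possible dimension. The Hessian on this face is non-degenerate, since otherwise $e$ would be constant along a line leading to a smaller face. By Cramer's rule, the denominators of this point divide a number depending only on $X$, $r$ and $N_0$. The same then holds for the value $\min e|_\Pi$. So, as the bases vary, these values lie in a discrete subgroup of $\RR$. They are bounded below, hence $e$ attains its global minimum at an extension $F$ of bounded level.

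\emph{Semistability.} Let $i\in S$ and $c\in[0,1)$, and let $W\subseteq F_i^c$ be a subbundle of rank $\rho$. Choose the basis so that $\rho$ of the vectors with $c_{ik}=c$ span the generic fibre of $W$. Raise their $c_{ik}$ to $c+\eps$, with $\eps>0$ small. Then $F_t$ changes only for $c<t_i\le c+\eps$. There it grows, and the quotient is the direct image to level one of $W(-\sum_{j\ne i}t_jE_j)$.

In passing from $W$ to this quotient, each weight $\beta$ of $W$ at a node on $E_j$ lowers the degree by $t_j+\{\beta-t_j\}$, where braces denote the fractional part. The mean of this quantity is $1$, so the mean degree of the quotient is $\deg W-\rho\nu_i$. Thus $e$ changes by
\[
-\eps\bigl(\deg W-\rho(c\delta_i+\mu_i)\bigr)+O(\eps^2),\qquad \mu_i=\nu_i-\gamma_i-\delta_i/2 .
\]
Hence $\mu(W)\le c\delta_i+\mu_i$.

Now take $c\in(0,1]$, normalize all $c_{ik}$ to lie in $(0,1]$, and lower those equal to $c$. The same computation gives $\mu(F_i^c)\ge c\delta_i+\mu_i$. As $F_i^1=F_i^0(-E_i)$, the bundle $F|_{\cE_i}$ is semistable of slope $\mu_i$. It remains to replace $F$ by $F(-D)$, where $D$ is the cycle supported on $S$ with $D\cdot E_i=\mu_i$ for $i\in S$.
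\end{proof}

Let $F,F'$ be extensions of $M,M'$, and let $\varphi:M\to M'$ be non-zero. Its \emph{order} is the cycle $D$ with $d_i=\min_{x\ne0}(w_i'(\varphi x)-w_i(x))$. Then $\varphi$ is a homomorphism $F\to F'(-D)$ that is non-zero on every $\cE_i$. Consequently
\begin{equation}\label{order}
D\cdot E_i\le\mu_{\max}(F'|_{\cE_i})-\mu_{\min}(F|_{\cE_i}).
\end{equation}
If both bundles are balanced, the maximum principle gives $D\ge0$. This proves the following.

\begin{corol}\label{equiv}
Restriction to $\breve X$ is an equivalence from the category of balanced bundles, of all levels, to the category of Cohen--Macaulay $A$-modules.
\end{corol}

\section{Families and their parameters}

\begin{defin}
Let $T=\Spec R$ be an affine variety, and let $A_R$ be the $\gm$-adic completion of $A\otimes_\kk R$.
\begin{itemize}
\item A \emph{family of Cohen--Macaulay modules} over $T$ is a finitely generated $A_R$-module $\cM$, flat over $R$, whose fibres $\cM(t)$ at closed points are Cohen--Macaulay $A$-modules.
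\item A family of modules or of bundles is \emph{effective} if each isomorphism class occurs among its fibres only finitely often.
\item The \emph{number of parameters} $p(r)=p(r,X)$ is the supremum of $\dim T$ over all effective families of Cohen--Macaulay modules of rank $r$.
\end{itemize}
\end{defin}
A family over $A\otimes R$, as in \cite{dgk}, gives one in our sense by completion. Adding a free summand shows that $p(r+1)\ge p(r)$.

Fix a level and a positive cycle $Z$ of this level. The stack $\Bun(Z)$ of vector bundles on $Z$ is algebraic \cite{lie}. Since $H^2$ vanishes, it is smooth, of dimension $h^1(\cEnd G)-h^0(\cEnd G)$ at $G$. For the same reason the restriction $\Bun(Z)\to\Bun(\cE)$ is smooth and surjective. The bundles of rank $r$ whose slopes on each $\cE_i$ lie in a given compact interval form an open substack of finite type. In particular, this holds for the balanced bundles of rank $r$.

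Let $\fX\subseteq\Bun(Z)$ be open and of finite type. Consider the irreducible locally closed substacks $\fS\subseteq\fX$ on which $h^j=h^j(Z,\cEnd G)$ is constant for $j=0,1$, and put
\begin{equation}\label{par}
\npar\fX=\max_\fS\,(\dim\fS+h^0)=\max_\fS\,(h^1-\codim\fS).
\end{equation}
Any constructible part of $\fX$ can be stratified by gerbes over varieties, and such a gerbe acquires a section over a generically finite cover. So this part is exhausted by finitely many effective families of bundles. For $\fX$ itself, the largest dimension of their bases is $\npar\fX$.

\begin{lemma}\label{lift}
Let $\cG$ be a vector bundle on $Z\times T$. After shrinking $T$, there is a family $\cM$ of Cohen--Macaulay modules over $T$ such that each $\cM(t)$ has an extension with restriction $\cG(t)$ to $Z$.
\end{lemma}
\begin{proof}
As $H^2$ vanishes, $\cG$ lifts successively to all $nZ\times T$. By the existence theorem \cite{ols}, it comes from a bundle $\cF$ on $\cY\times_X\Spec A_R$. The slopes of the fibres $\cF(t)$ are bounded. So \eqref{order}, applied to homomorphisms from $A$, and the maximum principle give one cycle $D$ with
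\[
H^0(\cY,\cF(t)(D))=H^0(\breve X,\cF(t))\quad\text{for all }t .
\]
The finite $A_R$-module $H^1(\cF(D))$ is killed by a power of $\gm$, so it is finite over $R$. After shrinking $T$ it is free over $R$. The sheaf $\cF(D)$ is flat over $R$ and has no higher cohomology. Hence $\cM=H^0(\cF(D))$ is flat over $R$ and commutes with passing to fibres.
\end{proof}

\begin{lemma}\label{constr}
If all Cohen--Macaulay modules of rank $r$ occur in finitely many families with bases of dimension at most $d$, then $p(r)\le d$.
\end{lemma}
\begin{proof}
Since $A$ is an isolated singularity, there is an $n$ such that Cohen--Macaulay modules are isomorphic as soon as they are isomorphic modulo $\gm^n$ \cite[Chapter 15]{lw}. So for families $\cM,\cM'$ over $T,T'$ the set $\{(t,t'):\cM(t)\simeq\cM'(t')\}$ is constructible, by Chevalley's theorem. If $\cM$ is effective, this set has finite fibres over $T'$, so its dimension is at most $\dim T'$. By assumption, $T$ is covered by the projections of finitely many such sets with $\dim T'\le d$.
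\end{proof}

\begin{prop}\label{count}
Let $\fX\subseteq\Bun(Z)$ be an open substack of finite type, consisting of bundles of rank $r$. Consider the bundles $F$ on $\cY$ with $F|_Z\in\fX$.
\begin{enumerate}
\item If such bundles are isomorphic whenever they extend isomorphic modules, then $p(r)\ge\npar\fX$.
\item If such bundles are determined by their restrictions to $Z$, and every Cohen--Macaulay module of rank $r$ has such an extension, then $p(r)\le\npar\fX$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Apply Lemma \ref{lift} to an effective family in $\fX$ of dimension $\npar\fX$. The resulting family of modules is effective.

(2) Lemma \ref{lift} and noetherian induction give finitely many families of modules, of dimension at most $\npar\fX$, that contain all modules of rank $r$. Now use Lemma \ref{constr}.
\end{proof}

\section{Lower bounds}

In this section the level matters. Call a bundle $F$ of rank $r$ \emph{even of level $N$} if it is defined at level $N$ and every $F_i^c$ with $c\in\frac1N\ZZ$ is an even bundle of rank $r/N$ on $C_i$. These bundles play the role of the characteristic coverings of graph manifolds in \cite{hem}.

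\begin{lemma}\label{chi}
If $F$ is even of level $N$ and $Z$ is a positive cycle of level $N$, then
\[
-\chi(Z,\cEnd F)=\frac{r^2}2\,Z\cdot\Bigl(Z-\Theta-\frac EN\Bigr).
\]
\end{lemma}
\begin{proof}
Put $K=-\Theta-E/N$. Then $k_{C_i}=\ka_i-\nu_i/N=(K+\cE_i)\cdot E_i$. For a cycle $D$ of level $N$, the invariant part of $(\cEnd F)(-D)|_{\cE_i}$ is even, of rank $r^2/N$ and slope $-D\cdot E_i$. By \eqref{rr1},
\[
-\chi(\cE_i,(\cEnd F)(-D))=\frac{r^2}2\,\cE_i\cdot(2D+\cE_i+K).
\]
This is the increase of $\frac{r^2}2D\cdot(D+K)$ when $\cE_i$ is added to $D$. Now build $Z$ from $0$ by such steps.
\end{proof}

\begin{lemma}\label{even}
Let $N\ge6$, or let $s=N=1$. In every sufficiently divisible rank there is a balanced even bundle of level $N$ on $\cE$.
\end{lemma}
\begin{proof}
For every $i$ and every $c\in\frac1N\ZZ\cap[0,1)$ we need an even semistable bundle of slope $c\delta_i$ on $C_i$. If $E_i$ is hyperbolic, then $k_{C_i}=\ka_i-\nu_i/N\ge0$ by \eqref{small}, and Lemma \ref{ss} applies.

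If $E_i$ is Euclidean, the following construction works for every $N$. Here $c\delta_i\in\frac1N\ZZ$, so a twist at a node reduces us to slope $0$. On a bridge with nodes $x,y$ take $\bigoplus_{j=0}^{N-1}\cO(\frac jN(x-y))$.

On a fork, let $x_1,x_2$ be the points of order $2$ and $x_3$ the node. For each $\beta\in\frac1N\ZZ/\ZZ$ there is a semistable bundle of rank $2$ and degree $0$ with weights $\{0,\frac12\}$ at $x_1,x_2$ and $\{\beta,-\beta\}$ at $x_3$:
\begin{itemize}
\item for $\beta=0$ take $\cO\oplus\cO(\frac12(x_1-x_2))$;
\item for $\beta=\frac12$ take $\cO(\frac12(x_1-x_3))\oplus\cO(\frac12(x_2-x_3))$;
\item otherwise take $\cO_{\mathbb P^1}(-1)^2$ with parabolic structure given by three distinct lines. A subbundle $\cO(-1)$ contains at most one of the lines, so all line subbundles have negative parabolic degree.
\end{itemize}
The sum over all $\beta$ is even.

Taking multiples, we may assume that all the chosen bundles have the same rank $r/N$. They give a bundle on each $\cE_i$ whose fibre at every node contains each character of $\mu_N^2$ exactly $r/N^2$ times. So these bundles can be glued.
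\end{proof}

\begin{theorem}\label{lower}
For every sufficiently divisible $r$,
\[
p(r)\ge\max\Bigl\{\frac{\vol(X)}8,\frac{\ka}{12},\frac1{84}\Bigr\}\,r^2 ,
\]
and $p(r)\ge\ka r^2/2$ if the resolution graph is star-shaped, that is, if $s=1$. For arbitrary $r$ these bounds hold up to $O(r)$.
\end{theorem}
\begin{proof}
Take $N$ as in Lemma \ref{even} and a positive cycle $Z$ of level $N$. The stack $\fX$ of balanced even bundles of rank $r$ on $Z$ is non-empty. Corollary \ref{equiv}, Proposition \ref{count} and Lemma \ref{chi} give
\[
p(r)\ge\npar\fX\ge\dim\fX=\frac{r^2}2\,Z\cdot\Bigl(Z-\Theta-\frac EN\Bigr).
\]
For $Z=\Theta/2$, with $N$ sufficiently divisible, the right side equals $r^2\bigl(\frac18\vol(X)+\frac{\ka}{4N}\bigr)$. For $Z=E/N$ it equals $\ka r^2/(2N)$. Here we may take $N=6$ always, and $N=1$ if $s=1$.

By \eqref{small}, $\ka/2\ge1/84$ if $s=1$, and $\ka/12\ge1/72$ if $s>1$. The last assertion holds because $p(r)$ is non-decreasing.
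\end{proof}

\section{Upper bounds}

Let $H$ be a bundle on $\cY$ and $D$ a positive cycle. The direct images of the bundles $H(-tD)$ on $Y$ form a decreasing filtration with a discrete set of rational jumps. The quotient at $t$ is the direct image of $H(-tD)|_\cE$. By the theorem on formal functions,
\begin{equation}\label{layers}
\begin{aligned}
h^1(\cY,H)&\le\sum_{t\ge0}h^1(\cE,H(-tD)),\\
h^1(\cY,H(-\cE))&\le\sum_{t>0}h^1(\cE,H(-tD)).
\end{aligned}
\end{equation}
Each term is computed at any level where it is defined.

\begin{lemma}\label{hyp}
If $F$ and $F'$ are balanced along the Euclidean components, then
\[
h^1(\cE,\cHom(F,F'))\le\sum_{\ka_i>0}\dim\Hom_{\cE_i}(F',F\otimes\omega).
\]
\end{lemma}
\begin{proof}
The left side is $\dim\Hom_\cE(F',F\otimes\omega)$. On a Euclidean component both $F'$ and $F\otimes\omega$ are semistable of degree $0$, so every homomorphism between them has constant rank there. Since $\cE$ is connected, a homomorphism that vanishes on all hyperbolic components is zero.
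\end{proof}

\begin{theorem}\label{upper}
For every $r$,
\[
p(r)\le r^2\sum_{\ka_i>0}(\theta_i+1)(\ka_i+1)\le43\,(\vol(X)+\ka)\,r^2 .
\]
\end{theorem}
\begin{proof}
Let $F,F'$ be balanced of rank $r$. On $\cE_i$ the bundles $F'(-t\Theta)$ and $F\otimes\omega$ are semistable of slopes $t\ka_i$ and $\ka_i$. By Lemma \ref{hyp}, $H^1(\cE,\cHom(F,F')(-t\Theta))=0$ for $t>1$. Put $Z=2\Theta$. Then \eqref{layers} gives $H^1(\cY,\cHom(F,F')(-Z))=0$. So an isomorphism $F|_Z\simeq F'|_Z$ lifts to $\cY$, and the lift is an isomorphism by Nakayama's lemma.

By Theorem \ref{exist}, Proposition \ref{count}(2) now applies to the stack of balanced bundles of rank $r$ on $Z$, at a suitable level. Using \eqref{par}, \eqref{layers} and Lemma \ref{hyp}, we obtain
\begin{equation}\label{main}
p(r)\le\max_F\ \sum_{\ka_i>0}\ \sum_{0\le t\le1}\dim\Hom_{\cE_i}(F(-t\Theta),F\otimes\omega),
\end{equation}
where $F$ runs through the balanced bundles of rank $r$.

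Put $\rho_i(t)=\sum_{0\le c<1}\rk F_i^c\cdot\rk F_i^{c+t\theta_i}$. By \eqref{hom}, the term of \eqref{main} indexed by $i,t$ is at most $(\ka_i+1)\rho_i(t)$. Also
\begin{equation}\label{rho}
\sum_{j/\theta_i\le t<(j+1)/\theta_i}\rho_i(t)=r^2\qquad\text{for every }j\in\ZZ .
\end{equation}
The segment $[0,1]$ is covered by $\lfloor\theta_i\rfloor+1$ of these intervals. This gives the first inequality. The second follows from $1\le42\ka_i$.
\end{proof}

Define $q(r)$ in the same way as $p(r)$, but using only families of indecomposable modules.

\begin{corol}\label{indec}
We have $\limsup q(r)/r^2=\limsup p(r)/r^2\ge1/84$.
\end{corol}
\begin{proof}
By the preceding proof, modules correspond bijectively to balanced bundles on $2\Theta$, and the correspondence respects direct sums. The indecomposable bundles of a given rank form a constructible set. By Lemma \ref{lift}, the indecomposable modules of rank $r$ are therefore exhausted by finitely many effective families of such modules. Taking direct sums and using Lemma \ref{constr}, we get $p(r)\le\max\sum q(r_j)$, the maximum being over all partitions $r=\sum r_j$. So if $q(r)\le cr^2$ for large $r$, then $p(r)\le cr^2+O(r)$.
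\end{proof}

\section{Very negative exceptional curves}

Here we find the exact leading term of $p(r)$ when the hyperbolic components are sufficiently negative. The shape of the graph, the genera and the arms are arbitrary.

We first bound the number of parameters of all bundles on $\cE$, semistable or not. The argument is that of Laumon \cite{lau} and Ginzburg \cite{gin} for the global nilpotent cone, adapted to nodal orbifold curves.

\begin{prop}\label{hitchin}
Let $\fX\subseteq\Bun(\cE)$ be an open substack of finite type, consisting of bundles $G$ of rank $r$ with fixed ranks $r_{ic}=\rk G_i^c$. Then
\[
\npar\fX\le\frac12\sum_i\sum_{0\le c<1}\ka_ir_{ic}^2+\Bigl(\frac\ka2+s\Bigr)r .
\]
\end{prop}
\begin{proof}
Let $U\to\fX$ be a smooth morphism from a connected affine scheme, with corresponding bundles $G_u$. The Kodaira--Spencer maps $T_uU\to H^1(\cEnd G_u)$ are surjective. By Serre duality, the pairs $(u,\varphi)$ with $\varphi\in H^0(\cEnd G_u\otimes\omega)$ form a closed cone $\mathcal H\subseteq T^*U$. The characteristic polynomials of $\varphi$ on the bundles $G_i^c$ define a morphism
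\[
\mathcal H\longrightarrow\mathbb A=\bigoplus_{i,c}\bigoplus_{j=1}^{r_{ic}}H^0(C_i,\omega^j).
\]
As $h^0(C_i,\omega^j)\le j\ka_i+1$, the dimension of $\mathbb A$ is at most the asserted bound.

Let $\Lambda$ be a reduced irreducible component of the fibre over $0$. We claim that $\dim\Lambda\le\dim U$. On a smooth dense open subset of $\Lambda$, the kernels of the powers of $\varphi$ form a family of flags of subbundles on each $\cE_i$. Shrinking this subset, we may assume that at each node the two flags have constant relative position.

A tangent vector to this subset gives a first order deformation of $G_u$ together with its flags. This deformation is trivial locally on $E$. Indeed, at a node one chooses a homogeneous basis of the fibre adapted to both flags, and extends it along each branch to a basis adapted to the flag of that branch. So its Kodaira--Spencer class comes from $H^1(\mathfrak p)$, where $\mathfrak p\subseteq\cEnd G_u$ is the sheaf of endomorphisms preserving all the flags. Since $\operatorname{tr}(\varphi\,\mathfrak p)=0$, this class pairs to zero with $\varphi$. Thus the tautological $1$-form of $T^*U$ vanishes on our subset, and so does its differential. The subset is isotropic, which proves the claim.

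Each component of $\mathcal H$ is a closed cone, so it meets the fibre over $0$. Hence $\dim\mathcal H\le\dim U+\dim\mathbb A$. The part of $\mathcal H$ over a stratum $\fS$ as in \eqref{par}, if non-empty, has dimension $\dim U-\codim\fS+h^1$. Therefore $h^1-\codim\fS\le\dim\mathbb A$.
\end{proof}

\begin{theorem}\label{exact}
Suppose that $b_i\ge10^7\ka_i$ for all $i$. Then
\[
p(r)=\frac\ka2\,r^2+O(r).
\]
\end{theorem}
The hypothesis is empty for Euclidean components. We have not tried to optimize the constant $10^7$.

\begin{proof}
By \eqref{small}, every hyperbolic component satisfies
\begin{equation}\label{numbers}
\ka_i+10\nu_i+1\le900\,\ka_i,\qquad \delta_i-2\nu_i>4000\cdot900\,\ka_i .
\end{equation}
Let $D_0$ be the cycle with coefficient $1$ at the hyperbolic components and with $D_0\cdot E_j=0$ at the Euclidean ones. It is positive, and we claim that $D_0\le2E$. By the minimality of $\widetilde X$, a bridge with $b_j=1$ has both nodes on one component, which must be hyperbolic. So if $D_1$ is the sum of $E$ and all such bridges, then $D_1\cdot E_j\le0$ for every Euclidean $E_j$. The maximum principle gives $D_0\le D_1\le2E$. In particular, $-D_0\cdot E_i\ge\delta_i-2\nu_i>2$ for hyperbolic $E_i$.

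\smallskip
\emph{The lower bound.} Let $\fX$ consist of the even bundles of rank $r$ and level one on $\cE$ that are balanced along the Euclidean components and have slopes in $[0,1]$ on the hyperbolic ones. For sufficiently divisible $r$ this stack is non-empty: use the proof of Lemma \ref{even} on the Euclidean components, and sums of line bundles on the others. By Lemma \ref{chi}, $\dim\fX=\ka r^2/2$.

Let $F,F'$ be bundles on $\cY_1$ with restrictions in $\fX$, and let $D$ be the order of a non-zero homomorphism between their modules. By \eqref{order}, $(D+\frac12D_0)\cdot E_i\le0$ for all $i$, so $D\ge-\frac12D_0$. Since $D$ is integral, its coefficients at the hyperbolic components are non-negative. Then $D\ge0$ by the maximum principle. So isomorphisms of modules extend to isomorphisms of bundles, and Proposition \ref{count}(1) gives $p(r)\ge\ka r^2/2$. By monotonicity, $p(r)\ge\ka r^2/2-O(r)$ for all $r$.

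\smallskip
\emph{Rounding the norms.} Let $M$ be any Cohen--Macaulay module of rank $r$, and let $F$ be its balanced extension, with norms $w_i$. For a hyperbolic $E_i$, place the mass $\rk F_i^c$ at the point $c\in\RR/\ZZ$. The total mass is $r$. The closed intervals of radius $1/4000$ around the points $j/1801$ are disjoint. So two of them, centred at $\alpha<\beta$ in $[0,1)$, have mass at most $r/1800$ each. Call these two intervals the \emph{windows}.

Define $f_i:\RR\to\frac12\ZZ$ by
\[
f_i=0\text{ on }[\alpha,\beta),\qquad f_i=\tfrac12\text{ on }[\beta,\alpha+1),\qquad f_i(c+1)=f_i(c)+1 .
\]
Let $r_i'\ge r_i''$ be the masses of the two arcs cut out by $\alpha$ and $\beta$.

The function $w_i'=f_i\circ w_i$ is a norm of level $2$, and $|w_i'-w_i|\le2$. By Theorem \ref{exist} we can complete these norms to an extension $F'$ of $M$ that is balanced along the Euclidean components, of a level depending only on $X$ and $r$. Apply \eqref{order} and the maximum principle to the identity of $M$, in both directions. Its orders are at least $-2D_0$, so $|w_j'-w_j|\le4$ for all $j$. We shall prove that
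\begin{equation}\label{cross}
h^1(\cY,(\cEnd F')(-\cE))\le\sum_{\ka_i>0}\ka_ir_i'r_i'' .
\end{equation}

Fix a hyperbolic $E_i$. Let $F''$ be the extension with the norm $w_i$ at $E_i$ and the norms $w_j'$ elsewhere, and put $G^c=(F'')_i^c$. This bundle lies between the twists of $F_i^c$ by $\mp4\sum_{j\ne i}E_j$. So its slopes differ from $c\delta_i$ by at most $4\nu_i$. For $h\in\frac12\ZZ$, the bundle $(F')_i^h$ has a filtration whose quotients are the $G^c$ with $f_i(c)=h$. It follows that
\[
\sum_{t>0}\dim\Hom_{\cE_i}(F'(-tD_0),F'\otimes\omega)
\]
is at most the sum of the numbers
\begin{equation}\label{pair}
\dim\Hom_{C_i}\bigl(G^{c'}(-t(D_0-E_i)),\,G^c\otimes\omega\bigr)
\end{equation}
over all pairs $(c,c')$ with $c\in[\alpha,\alpha+1)$ and $t=f_i(c')-f_i(c)>0$.

For such a pair $c'>c$ and $t\le c'-c+1$. The largest slope of the target in \eqref{pair} minus the smallest slope of the source is at most
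\[
\ka_i+8\nu_i+2t\nu_i-(c'-c)\delta_i\le\ka_i+10\nu_i-(c'-c)(\delta_i-2\nu_i).
\]
By \eqref{hom} and \eqref{numbers}, the number \eqref{pair} is at most $900\ka_i\rk G^c\rk G^{c'}$, and it is zero unless $c'-c<1/4000$. In that case $c$ and $c'$ lie in the same window and on different arcs.

The part of a window on the heavier arc has mass at most $r/1800$. The parts of both windows on the lighter arc have total mass at most $r_i''$. So the whole sum is at most
\[
900\ka_i\cdot\frac r{1800}\cdot r_i''\le\ka_ir_i'r_i'' .
\]
Now \eqref{cross} follows from \eqref{layers} with $D=D_0$ and from Lemma \ref{hyp}.

\smallskip
\emph{The upper bound.} The slopes of $F'$ on the hyperbolic components lie in a compact interval $I$ that does not depend on $M$. Consider all bundles that have slopes in $I$ there and are balanced along the Euclidean components. If $Z$ is a large multiple of $D_0$, they are determined by their restrictions to $Z$. This follows from \eqref{layers} and Lemma \ref{hyp}, as in the proof of Theorem \ref{upper}.

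Let $\fX$ be the stack of those bundles $G$ of this kind on $Z$, of rank $r$ and of the level fixed above, that satisfy two more conditions:
\begin{itemize}
\item for hyperbolic $E_i$, the ranks $r_i',r_i''$ of $G_i^0$ and $G_i^{1/2}$ add up to $r$;
\item $h^1(Z-\cE,(\cEnd G)(-\cE))\le\sum\ka_ir_i'r_i''$.
\end{itemize}
It is open and of finite type. By \eqref{cross} it contains every $F'|_Z$, so $p(r)\le\npar\fX$ by Proposition \ref{count}(2).

On $\fX$ we have $h^1(Z,\cEnd G)\le h^1(\cE,\cEnd G)+\sum\ka_ir_i'r_i''$. Restriction to $\cE$ is smooth, so taking preimages preserves codimension. By \eqref{par} and Proposition \ref{hitchin},
\[
\npar\fX\le\max\sum_{\ka_i>0}\ka_i\Bigl(\frac{(r_i')^2+(r_i'')^2}2+r_i'r_i''\Bigr)+\Bigl(\frac\ka2+s\Bigr)r=\frac\ka2r^2+\Bigl(\frac\ka2+s\Bigr)r .\qedhere
\]
\end{proof}

\begin{exam}
Let the graph consist of a rational curve of self-intersection $-b$ and three rational curves of self-intersections $-2,-3,-7$ attached to it. Such a singularity is given by the section ring of a $\QQ$-divisor on $\mathbb P^1$. Here $\ka=1/42$, so $p(r)=r^2/84+O(r)$ for large $b$. Thus the constant $1/84$ in Theorem \ref{lower} cannot be improved.
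\end{exam}

\section{Coverings}

In this section $\kk=\CC$ and $0<\eps\le1/2$. Write $x^+=\max(x,0)$. Let $C$ be a smooth projective curve and $k>0$ a number. Call the pair $(C,k)$ \emph{$\eps$-good} if
\[
h^0(C,W)\le\bigl((\mu_{\max}(W)-k/2)^++\eps k\bigr)\rk W
\]
for every vector bundle $W$ on $C$.

If $(C,k)$ is $\eps$-good and $f:C'\to C$ is finite of degree $d$, then $(C',dk)$ is $\eps$-good. Indeed, $f^*$ preserves semistability, so $\mu_{\max}(f_*W)\le\mu_{\max}(W)/d$ by adjunction, while $h^0(W)=h^0(f_*W)$.

The next lemma uses the method of limit multiplicities \cite{dw}.

\begin{lemma}\label{good}
Let $O$ be a possibly punctured orbifold curve of Euler characteristic $-k<0$. It has a finite orbifold covering, of some degree $d$, by a punctured curve whose compactification $C$ makes $(C,dk)$ an $\eps$-good pair.
\end{lemma}
\begin{proof}
The orbifold fundamental group is virtually torsion free and residually finite. So there is a covering without orbifold points that is highly ramified at all punctures. For its genus $g$ and its number $\nu$ of punctures we have $dk=2g-2+\nu$, and we can arrange that $\nu\le\eps dk$. In particular, $g\ge2$.

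These relations persist in unramified coverings of the compactification $C$. By residual finiteness we may therefore also assume that the hyperbolic metric of $C$ has large injectivity radius. Precisely, let every point be the centre of an embedded copy of the part $\{|z|<R\}$ of the Poincar\'e disc, where $L=-\log(1-R^2)\ge1/\eps$.

Let $W$ be stable of slope $\mu\le g-1$. By \cite{ns} it has a projectively flat Hermitian metric of constant curvature. On each such disc it is trivial, with squared norm $|f|^2(1-|z|^2)^{\mu/(g-1)}$. Since $|f|^2$ is subharmonic, a global section $f$ satisfies
\[
\|f\|_{L^2}^2\ge|f(0)|^2\int_{|z|<R}\frac{4\,dx\,dy}{1-|z|^2}=4\pi L\,|f(0)|^2 .
\]
So evaluation at any point has squared operator norm at most $1/(4\pi L)$. For an orthonormal basis $(f_j)$ of $H^0(W)$ this gives $\sum|f_j|^2\le\rk W/(4\pi L)$ everywhere. The area of $C$ is $4\pi(g-1)$, so integration yields $h^0(W)\le\eps(g-1)\rk W$.

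For a stable bundle of slope greater than $g-1$, the same bound holds for $h^1$ by Serre duality. Filtering an arbitrary bundle $W$ by stable ones and using Riemann--Roch, we get
\[
h^0(W)\le\bigl((\mu_{\max}(W)-g+1)^++\eps(g-1)\bigr)\rk W .
\]
It remains to note that $g-1=dk/2-\nu/2$ and $\nu/2+\eps(g-1)\le\eps dk$.
\end{proof}

\begin{theorem}\label{cover}
There is a finite covering $X'\to X$ by a normal surface singularity, unramified outside the closed point, such that
\[
p(r,X')\le\Bigl(\frac18+2\eps\Bigr)\vol(X')\,r^2\qquad\text{for all }r .
\]
Consequently, with the infimum taken over all finite coverings unramified outside the closed point,
\[
\frac{\vol(X)}8=\inf_{X'\to X}\ \frac1{\deg(X'/X)}\,\limsup_{r\to\infty}\frac{p(r,X')}{r^2}.
\]
\end{theorem}
\begin{proof}
Suppose first that for every hyperbolic component the pair $(E_i,\ka_i)$ is $\eps$-good and $\theta_i\ge1/\eps$. We show that $X'=X$ will do.

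Let $F$ be balanced. In characteristic $0$, tensor products of semistable bundles on an orbifold curve are semistable. So the invariant part of $(\cEnd F)(t\Theta)\otimes\omega$ on $\cE_i$ is semistable of slope $(1-t)\ka_i$. Its direct image $W$ on $E_i$ has rank $\rho_i(t)$ and satisfies $\mu_{\max}(W)\le(1-t)\ka_i$. The corresponding term of \eqref{main} is $h^0(W)$. Using \eqref{rho}, we obtain
\begin{align*}
\frac{p(r)}{r^2}&\le\sum_{\ka_i>0}\ka_i\sum_{0\le j\le\theta_i}\Bigl(\Bigl(\frac12-\frac j{\theta_i}\Bigr)^++\eps\Bigr)\\
&\le\sum_{\ka_i>0}\ka_i\Bigl(\frac{\theta_i}8+\frac12+\eps\theta_i+\eps\Bigr)\le\Bigl(\frac18+2\eps\Bigr)\vol(X).
\end{align*}

Now we construct a covering with these two properties. Being an isolated singularity, $X$ is the completion of an analytic germ. Finite coverings of its link $\Sigma$ give coverings $X'\to X$ unramified outside the closed point. We use three known facts.
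\begin{itemize}
\item The link is irreducible, and each hyperbolic $E_i$ corresponds to a Seifert piece $\Sigma_i$ of its JSJ decomposition \cite{neu}. The base $O_i$ of $\Sigma_i$ is $C_i$ with the nodes removed, and $\chi(O_i)=-\ka_i$. The general fibre $h_i$ is a small loop around $E_i$. It has infinite order.
\item The group $\pi_1(\Sigma)$ is residually finite and induces the full profinite topology on each $\pi_1(\Sigma_i)$; see \cite{hem} and \cite[Theorem A]{wz}.
\item On suitable resolutions, the nef part $P'$ for $X'$ is the pull-back of $P$ \cite{wa1}. Hence $\vol(X')=\deg(X'/X)\vol(X)$. By the projection formula, the hyperbolic components $E'$ of $X'$ are the divisors lying over the hyperbolic components $E_i$. If $E'\to E_i$ has degree $d$ and the ramification index along $E'$ is $e$, then $\ka'=d\ka_i$ and $\theta'=e\theta_i$.
\end{itemize}

For each hyperbolic $E_i$ choose a covering of $O_i$ as in Lemma \ref{good}. Choose a subgroup $\Gamma_i\subseteq\pi_1(\Sigma_i)$ of finite index that maps into the group of this covering and contains no $h_i^j$ with $0<j<1/(\eps\theta_i)$. There is a normal subgroup $\Gamma\subseteq\pi_1(\Sigma)$ of finite index with $\Gamma\cap\pi_1(\Sigma_i)\subseteq\Gamma_i$ for all these $i$. Let $X'$ be the corresponding covering.

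For each hyperbolic $E'$, the map $E'\to E_i$ factors through the curve given by Lemma \ref{good}, so $(E',\ka')$ is $\eps$-good. The index $e$ is the order of $h_i$ modulo $\Gamma$, so $\theta'\ge1/\eps$. This proves the first assertion. The second follows from the first, from Theorem \ref{lower} applied to $X'$, and from the multiplicativity of the volume.
\end{proof}

\section{Summary and conjectures}

Table 1 collects the results. Its first two lines are those of \cite{aus,esn,kah,dgk}, in characteristic $0$. In the third line we used that $\max\{\vol/8,\ka/12\}\ge(\vol+\ka)/20$.

\begin{table}[ht]
\caption{Parameters of Cohen--Macaulay modules of rank $r$}
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|l|l|}
\hline
singularity & number of parameters\\
\hline\hline
quotient & $0$\\
\hline
other log canonical & at most $r$\\
\hline
not log canonical & at least $\frac1{20}(\vol+\ka)r^2-O(r)$,\\
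 & at least $\frac1{84}r^2-O(r)$,\\
 & at most $43(\vol+\ka)r^2$\\
\hline
\quad with $b_i\ge10^7\ka_i$ & $\frac12\ka r^2+O(r)$\\
\hline
\quad coverings of Theorem \ref{cover} & at least $\frac18\vol\cdot r^2-O(r)$,\\
 & at most $(\frac18+2\eps)\vol\cdot r^2$\\
\hline
\end{tabular}
\end{table}

Two natural statements are not proved here.

\begin{conjecture}
Let $X$ be a normal surface singularity that is not log canonical.
\begin{enumerate}
\item The bound $p(r,X)\ge\frac12\ka(X)r^2-O(r)$ holds for every resolution graph.
\item The limit of $p(r,X)/r^2$ exists and depends only on the resolution graph.
\end{enumerate}
\end{conjecture}

Theorem \ref{exact} proves both parts when the hyperbolic components are sufficiently negative. Theorem \ref{lower} proves the first part for star-shaped graphs, and up to a factor $6$ for all graphs.

\begin{remk}
The following comparison suggests that the exact limit is hard to find even for minimally elliptic singularities. Suppose that the exceptional curve of the minimal resolution is a cuspidal cubic of self-intersection $-d$. Then the graph of $\widetilde X$ is a star with arms of orders $2$, $3$ and $d+6$, and Theorem \ref{lower} gives
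\[
p(r)\ge\Bigl(\frac1{12}-\frac1{2(d+6)}\Bigr)r^2-O(r).
\]
Vector bundles on a cuspidal cubic with a given pull-back to its normalization correspond to the coadjoint orbits of a parabolic subgroup of $\mathrm{GL}_r$. The limiting value $r^2/12$ is the exponent in Higman's lower bound for the number of conjugacy classes of the unitriangular group \cite{hig}. As far as we know, it is open whether that bound is sharp; see \cite{sof}.
\end{remk}

\end{document}
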